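\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\dep}{\mathsf{D}}
\newcommand{\Ts}{\mathrm{Ts}}
\newcommand{\Peb}{\mathrm{Peb}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathcal{F}}

\title{Resolution beyond Linear Space: Exponential Time-Space Tradeoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every unsatisfiable CNF formula of size $N$ has a resolution refutation that stores $O(N)$ clauses, but this refutation can be far longer than the shortest one. Beame, Beck and Impagliazzo, and Beck, Nordstr\"om and Tang, proved that even a superlinear bound on space can cost a superpolynomial factor in length. It remained open whether the cost can be exponential. We show that it can. For every constant $c$ there are $12$-CNF formulas of size $N$ that have refutations of length $N^{O(c)}$, while every refutation in space $N^c$ has length $2^{\Omega(N/\log^4N)}$.

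The formulas come from a construction that enlarges any unsatisfiable $3$-CNF $F$ by a factor $O(w^4)$. Constant-width refutations of $F$ carry over at a cost of $2^{O(w)}$, but in space $2^{w/20}$ the length is exponential in $w$ times the decision-tree depth of $F$. The proof applies a recursive splitting, resembling the small-space SAT algorithm of Chen, Lou, Papakonstantinou and Tang, to the refutation itself.

The same argument determines the small-space length of Tseitin formulas on long grids of height $w$: it is $2^{\Theta(w\log N)}$. The previous lower bound had $\log\log N/\log\log\log N$ in place of $\log N$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Resolution is the proof system behind clause-learning SAT solvers. The length of a refutation models the running time of a solver. Its space, the number of clauses that must be stored at once, models the memory. Solvers discard most of the clauses they learn, so it is natural to ask how much length a bound on space can cost.

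An unsatisfiable formula of size $N$ can always be refuted in space $O(N)$ \cite{ET01}, and a solver has at least that much memory, since it stores its input. The regime relevant to solvers is therefore that of \emph{superlinear} space. The first tradeoffs in this regime are due to Beame, Beck and Impagliazzo \cite{BBI16}. Beck, Nordstr\"om and Tang \cite{BNT13} extended them to Tseitin formulas on grids of height $w$. These formulas have refutations of length $N\cdot2^{O(w)}$, and a refutation of length $T$ and space $S$ satisfies
\begin{equation}\label{eq:old}
T\ \ge\ \big(2^{\Omega(w)}/S\big)^{\Omega(\log\log N/\log\log\log N)}.
\end{equation}
For $w=\Theta(\log N)$, a polynomial bound on space thus turns polynomial length into slightly superpolynomial length. Since these formulas have small path-width, the loss for them is never more than quasi-polynomial. This left the following question; see \cite{Nor13,BN21} for background.

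\medskip\noindent
\textbf{Question.} Are there formulas of size $N$ with refutations of polynomial length, such that every refutation in space $O(N)$, or even in space $N^c$, has exponential length?
\medskip

We answer this affirmatively for every constant $c$. We also raise the exponent in \eqref{eq:old} to $\Omega(\log N)$, which is optimal. Both results are unconditional and hold for general, dag-like resolution.

\paragraph{Related work}
Clause space was introduced in \cite{ET01,ABRW02}. Ben-Sasson and Nordstr\"om \cite{BN11} proved exponential length-space tradeoffs by substituting parities into pebbling formulas. Their space bounds are below the size of the formula. To our knowledge, \eqref{eq:old} is the strongest tradeoff previously known above that size. It holds for polynomial calculus as well \cite{BNT13}, whereas our results concern resolution only.

Tradeoffs in which one measure is pushed beyond its worst-case upper bound are called supercritical. They are known for width against tree-like size \cite{Raz16}, and for size against depth \cite{RFJNP25,GMRS25}. Berkholz and Nordstr\"om \cite{BN20} proved one for width against space, where the space exceeds the number of variables but not the size of the formula.

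On the algorithmic side, Alekhnovich and Razborov \cite{AR02} asked whether formulas of small width can be decided efficiently in small space. Chen, Lou, Papakonstantinou and Tang \cite{CLPT11} (see also \cite{ACLPT14}) gave a polynomial-space algorithm that runs in time $2^{O(w\log N)}$ on formulas of tree-width $w$, together with a family of tradeoff algorithms. They do not study resolution.

\paragraph{Our contribution and techniques}
From a $3$-CNF $F$ and a parameter $w$ we build a $12$-CNF $\Phi(F,w)$ of size $O(|F|w^4)$ (Section~\ref{sec:basic}). If $F$ has a refutation of length $L$ and constant width, then $\Phi(F,w)$ has one of length $L\cdot2^{O(w)}$. Theorem~\ref{thm:lift} says that in space $2^{w/20}$ the length must be $2^{\Omega(w\dep(F))}$, where $\dep(F)$ is the decision-tree depth of $F$. Pebbling formulas have constant width and almost linear depth. Taking $w=\Theta(c\log N)$ then answers the Question (Theorem~\ref{thm:main}).

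The first ingredient is a recursion resembling that of \cite{CLPT11}. It splits a decomposition, fixes values only at the splitting nodes, and continues on pieces that have a bounded number of splitting nodes on their boundary. Its cost is governed by the depth of the recursion. We use it twice. Run on the formula, it gives our space-efficient refutations. For the lower bound we run it on the \emph{refutation}, which is a path decomposition of the proof graph whose bags are the memory configurations. The recursion locates a falsified axiom after fixing only $O(\log T+w)$ variables, and an adversary shows that many more are needed.

Several parts of this argument have earlier sources. Searching through the configurations of a refutation appears in \cite{HN12}. The hierarchy of time intervals, and a union bound over tuples of clauses that survive a random restriction, come from \cite{BBI16,BNT13}. Those papers measure progress by the complexity of single clauses, a measure with only logarithmically many levels. We replace it by an adversary whose options shrink over time. Its definition is in the style of \cite{AD08,EGM04}.

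The second ingredient is a gadget of size $\mathrm{poly}(w)$ that enforces a clause on parities of $w$ bits, in such a way that a small set of variables reveals nothing about these parities. Expanding a product of parities into products of their bits, and masking the partial sums, is the idea behind the private circuits of Ishai, Sahai and Wagner \cite{ISW03}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are to base $2$. The size $|\Psi|$ of a CNF formula $\Psi$ is its number of clauses; all our formulas have clauses of constant width. A partial assignment $\rho$ has domain $\dom\rho$, and $|\rho|=|\dom\rho|$. It \emph{falsifies} a clause if it sets all literals of the clause to $0$. A constraint on a set of variables is always written as a CNF in the canonical way: for each violating assignment there is one clause, which mentions all these variables.

The \emph{doubling} $\Psi^\oplus$ of $\Psi$ has two copies $y',y''$ of each variable $y$. Each clause of $\Psi$ is replaced by the canonical CNF of the constraint obtained by substituting $y'\oplus y''$ for every $y$. For a clause $C$ over the copies, $\var(C)$ is the set of variables of $\Psi$ that have a copy in $C$.

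Throughout, $w\ge60$ is an even integer.

\subsection{Resolution, space and depth}
\begin{definition}
A \emph{refutation} of $\Psi$ is a sequence $\M_0,\dots,\M_T$ of sets of clauses, called \emph{configurations}, such that $\M_0=\emptyset$ and $\M_T$ contains the empty clause. Each $\M_{t+1}$ is a subset of $\M_t\cup\{C\}$, where $C$ is a clause of $\Psi$ (an \emph{axiom}), a resolvent of two clauses of $\M_t$, or a weakening of a clause of $\M_t$. The \emph{length} is $T$, the \emph{space} is $\max_t|\M_t|$, and the \emph{width} is the largest number of literals in a clause that occurs.
\end{definition}

Our lower bounds use only that a new clause is an axiom or is implied by at most two clauses of $\M_t$.

The \emph{depth} $\dep(\Psi)$ of an unsatisfiable formula is the least depth of a decision tree over its variables in which the answers on every branch falsify an axiom. The following facts are standard; see \cite{ET01,BN21}.

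\begin{lemma}\label{lem:standard}
\begin{inparaenum}[(a)]
\item A formula of depth $d$ has a refutation of length $O(2^d)$ and space $d+O(1)$.
\item If a set of clauses over $s$ variables implies a clause $C$ over these variables, then $C$ can be derived from them in $O(2^s)$ steps.
\end{inparaenum}
\end{lemma}

\subsection{Parities, grids, and faults}\label{subsec:grids}
Suppose that every variable of a $3$-CNF is replaced by the parity of $w$ new bits. Remembering the value of an old variable now takes $2^{w-1}$ clauses, which is the effect we want. However, writing down an axiom takes at least as many clauses, so the formula is larger than the memory it defeats. Auxiliary variables for partial sums would make the formula small, but then the value of an old variable could be stored in one of them. We avoid both problems by spreading every partial sum over the $w$ rows of a grid.

Let $\Gamma$ be a grid graph with $w$ rows and at least $w$ columns. Each edge is a variable. Each vertex has a \emph{charge}, which is a constant or a function of variables that are not edges. The constraint of a vertex says that its incident edges sum to its charge modulo $2$. A \emph{fault} of a total assignment is a vertex whose constraint is violated. Summing the constraints shows that the number of faults has the parity of the total charge.

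Let $Q$ be a set of variables. Rows and columns are regarded as paths, and one is \emph{intact} if none of its edges is in $Q$. A vertex is \emph{$Q$-free} if it is connected in $\Gamma-Q$ to an intact column. Two observations will be used repeatedly. A $Q$-free vertex is $Q'$-free for every $Q'\subseteq Q$. A vertex all of whose edges are in $Q$ is not $Q$-free.

\begin{lemma}\label{lem:move}
Suppose that $Q$ contains fewer than $w$ edges of $\Gamma$. Then $\Gamma$ has an intact column. Moreover, let $z$ be a $Q$-free vertex, and let $\alpha$ be an assignment all of whose faults in $\Gamma$ are $Q$-free. By flipping edges of $\Gamma$ outside $Q$ one can change $\alpha$ so that it has no fault in $\Gamma$ except possibly $z$.
\end{lemma}
\begin{proof}
Every edge lies in exactly one row or one column, so there are an intact row and an intact column. The intact row meets every intact column. Hence the $Q$-free vertices form one component of $\Gamma-Q$. For each fault $v\ne z$, flip the edges of a path from $v$ to $z$ in this component. Such a flip changes the status of $v$ and $z$ only.
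\end{proof}

The lemma and its proof apply equally when $\Gamma$ consists of at least $w$ consecutive columns of a longer grid.

\section{The formulas and two basic refutations}\label{sec:basic}
We define two families of formulas and refute each in two ways. The refutations are the analogues of the two basic algorithms of \cite{CLPT11}: dynamic programming and recursive splitting. For the first family they appear in \cite{BBI16,BNT13}.

\subsection{The formulas}
The \emph{Tseitin formula} $\Ts_{w,\ell}$, for $\ell\ge w$, consists of the constraints of a grid with $w$ rows and $\ell$ columns in which one vertex has charge $1$ and the others have charge $0$. Its doubling $\Ts_{w,\ell}^\oplus$ is an $8$-CNF of size $\Theta(w\ell)$.

Now let $F$ be an unsatisfiable CNF in which each clause has one, two or three literals, on distinct variables. For each variable $x$ of $F$ introduce $w$ \emph{shares} $x_1,\dots,x_w$. The \emph{secret} of $x$ is $x_1\oplus\dots\oplus x_w$.

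Let $D$ be a clause of $F$ with variables $x^1,\dots,x^k$. Put $\lambda^j_i=x^j_i$, except that $\lambda^j_1=x^j_1\oplus1$ when $x^j$ occurs positively in $D$. Then $\bigoplus_i\lambda^j_i=1$ exactly when the secrets make the $j$-th literal of $D$ false. Consequently
\begin{equation}\label{eq:expand}
\bigoplus_{(i_1,\dots,i_k)\in[w]^k}\lambda^1_{i_1}\cdots\lambda^k_{i_k}=1
\quad\Longleftrightarrow\quad\text{the secrets falsify }D.
\end{equation}
Let $\Gamma_D$ be a grid with its own edge variables, $w$ rows, and one column for each tuple in $[w]^k$. The top vertex of column $(i_1,\dots,i_k)$ has charge $\lambda^1_{i_1}\cdots\lambda^k_{i_k}$. All other charges are $0$. By \eqref{eq:expand}, \emph{the number of faults in $\Gamma_D$ is odd if and only if the secrets falsify $D$}.

\begin{definition}
The formula $F^{[w]}$ consists of the constraints of all grids $\Gamma_D$ with $D\in F$, and $\Phi(F,w)=(F^{[w]})^\oplus$.
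\end{definition}

A top vertex involves at most three edges and three shares, and any other vertex involves at most four edges. So $\Phi(F,w)$ is an unsatisfiable $12$-CNF, and $|F|\le|\Phi(F,w)|=O(|F|w^4)$.

\subsection{Time-efficient refutation}
\begin{lemma}\label{lem:time}
The formula $\Ts^\oplus_{w,\ell}$ has a refutation of length $\ell\cdot2^{O(w)}$. If $F$ has a refutation of length $L$ and width at most $W$, where $W\ge3$, then $\Phi(F,w)$ has a refutation of length $L\cdot2^{O(Ww)}$.
\end{lemma}
\begin{proof}
We represent every constraint by its canonical CNF over the copies of its variables. Order the vertices of a grid column by column, each column from top to bottom. Let $E_t$ be the sum modulo $2$ of the first $t$ constraints. Edges with both ends among the first $t$ vertices cancel. So $E_t$ involves at most $w+1$ edges and, in $\Gamma_D$, at most $3w$ shares. It is implied by $E_{t-1}$ and the $t$-th constraint. By Lemma~\ref{lem:standard}(b), all its clauses can be derived from these in $2^{O(w)}$ steps. The last $E_t$ says that the total charge is $0$. For the Tseitin formula this is the empty clause.

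For a clause $C$ over the variables of $F$, let $C^*$ be the constraint that the secrets satisfy $C$. By \eqref{eq:expand}, the sweep above derives $D^*$ from the constraints of $\Gamma_D$ in $w^4\cdot2^{O(w)}=2^{O(w)}$ steps. If $C$ is inferred from $C_1,C_2$ in the refutation of $F$, then $C_1^*$ and $C_2^*$ imply $C^*$, and the three constraints involve $O(Ww)$ variables. So each step of that refutation can be simulated in $2^{O(Ww)}$ steps. When $C$ is empty, $C^*$ is the empty clause.
\end{proof}

\subsection{Space-efficient refutation}
\begin{lemma}\label{lem:space}
The formula $\Ts^\oplus_{w,\ell}$ has a refutation of length $2^{O(d)}$ and space $O(d)$ for $d=w\log\ell$. The same holds for $\Phi(F,w)$ with $d=w(\dep(F)+\log w)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:standard}(a) it suffices to give decision trees of depth $O(d)$. Doubling costs a factor $2$ in depth, so we work with the undoubled formulas.

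Suppose that the charges of a grid with $\ell$ columns are known and have odd sum. We maintain an interval of columns that contains an odd number of faults and whose outgoing edges have been queried. Split it in the middle and query the $w$ edges between the halves. This determines the parity of the number of faults in each half, and we continue in the odd half. After at most $\lceil\log\ell\rceil$ splittings one column remains. Querying its edges reveals a falsified axiom.

For $F^{[w]}$, first follow an optimal decision tree for $F$, querying all shares of each variable it asks for. This finds a clause $D$ falsified by the secrets. All charges of $\Gamma_D$ are then known and have odd sum, and $\Gamma_D$ has at most $w^3$ columns.
\end{proof}

\section{Lower bounds for time-space tradeoffs}\label{sec:lower}
In this section we show that nothing much shorter than the refutation of Lemma~\ref{lem:space} is possible until the space is exponential in $w$.

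\begin{theorem}\label{thm:lift}
Every refutation of $\Phi(F,w)$ in space at most $2^{w/20}$ has length at least $2^{w(\dep(F)-17)/180}$.
\end{theorem}

The proof has two independent parts. Lemma~\ref{lem:split} turns a suitable adversary strategy for any formula into a tradeoff for its doubling. We then construct strategies, first for Tseitin formulas and then for $F^{[w]}$.

\subsection{Strategies}
With superlinear space a configuration may contain all the axioms, and then no assignment satisfies it. So we cannot search for the first configuration that an assignment violates. Instead, an adversary keeps a family of partial assignments that it still regards as possible, and we test clauses against this family one at a time.

\begin{definition}\label{def:strategy}
A \emph{position} for $\Psi$ is a pair $(\rho,\F)$ with $\rho\in\F$, where $\F$ is a family of partial assignments that is closed under taking subassignments and no member of which falsifies an axiom. A \emph{$(u,m)$-strategy} is a set $\mathcal P$ of positions with the following properties.
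\begin{enumerate}[(S1)]
\item $\mathcal P$ contains a position with $\rho=\emptyset$.
\item If $(\rho,\F)\in\mathcal P$, $|\rho|<m$ and $y\notin\dom\rho$, then $\F$ contains an extension of $\rho$ with domain $\dom\rho\cup\{y\}$.
\item If $(\rho,\F)\in\mathcal P$ and $\sigma\in\F$ extends $\rho$ with $|\sigma|\le\min\{|\rho|+u,\,m\}$, then $(\sigma,\F')\in\mathcal P$ for some $\F'\subseteq\F$.
\end{enumerate}
\end{definition}

We call an application of (S3) \emph{committing to} $\sigma$. To \emph{query} a variable is to apply (S2) and commit to the result. In both moves $\rho$ grows and $\F$ shrinks or stays the same.

\subsection{Splitting a refutation}
\begin{lemma}\label{lem:split}
Let $u\ge30$ and suppose that $\Psi$ has a $(u,m)$-strategy. Then every refutation of $\Psi^\oplus$ in space at most $2^{u/10}$ has length at least $2^{(m-5u)/30}$.
\end{lemma}

For the proof, fix a refutation of length $T$ and space $S\le2^{u/10}$. Let $r=2^{\lceil u/10\rceil}$, and let $h$ be the least positive integer with $r^h\ge T$. Repeat the last configuration until the length is exactly $r^h$.

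Split the interval $[0,r^h]$ into $r$ equal parts, split each part in the same way, and continue down to intervals of length $1$. This gives a tree of intervals with $h$ levels of inner nodes and $r^h$ leaves. An inner node has $r-1$ \emph{splitting times}. Its \emph{pool} is the set of at most $rS$ clauses in the configurations at these times.

\paragraph{The restriction}
We use the usual random restriction for doubled formulas \cite{Ben09}. Independently for each variable $y$ of $\Psi$, choose one of the two copies and a bit $b$ uniformly at random. Replace the chosen copy by $b$ and the other copy by the literal $y\oplus b$. Call this substitution $\pi$.

A clause $C$ \emph{survives} if $\pi$ sets none of its literals to $1$. It then becomes a clause $C|_\pi$ whose variables are in $\var(C)$. Since $\pi$ maps $y'\oplus y''$ to $y$, a surviving axiom of $\Psi^\oplus$ becomes an axiom of $\Psi$.

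A \emph{record} consists of a leaf of the tree and, for each of its $h$ proper ancestors, a subset of the pool of that ancestor. Let $j$ be the total size of these subsets, and let $s$ be the size of the union of the sets $\var(C)$ over their clauses. The record is \emph{wide} if $s\ge uj$ and $s\ge2hu$.

\begin{claim}\label{clm:restriction}
For some $\pi$, no wide record has all its clauses surviving.
\end{claim}
\begin{proof}
Fix a wide record. For each of its $s$ variables, select one occurrence of a copy in one of the clauses. The selected literals are set to $1$ independently, each with probability $1/4$. So all clauses survive with probability at most
\[
(3/4)^s\le2^{-0.4s}\le2^{-0.3uj-0.2hu}.
\]
There are at most $2^{h+j}$ ways to distribute $j$ among the levels, and hence at most $(2r)^h(2rS)^j$ records with a given $j$. A wide record has $j\ge1$. We have $2r\le4\cdot2^{u/10}$, $2rS\le4\cdot2^{u/5}$, and $4\cdot2^{-u/10}\le1/2$. So the probability that the claim fails for $\pi$ is at most
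\[
\big(2r\cdot2^{-0.2u}\big)^h\sum_{j\ge1}\big(2rS\cdot2^{-0.3u}\big)^j\le2^{-h}\sum_{j\ge1}2^{-j}<1.\qedhere
\]
\end{proof}

\paragraph{The recursion}
Fix such a $\pi$. At a position $(\rho,\F)$, call a time $t$ \emph{exposed} if some member of $\F$ that extends $\rho$ falsifies $C|_\pi$ for a surviving clause $C\in\M_t$. A time that is not exposed stays so after any move. Algorithm~\ref{alg:split} starts from the position in (S1) and descends the tree of intervals.

\begin{algorithm}[ht]
\caption{Splitting a refutation}\label{alg:split}
\begin{algorithmic}[1]
\STATE $[a,b]\leftarrow[0,r^h]$
\WHILE{$b-a>1$}
  \STATE let $a=t_0<t_1<\dots<t_r=b$ be equally spaced
  \WHILE{a surviving clause $C$ in the pool of $[a,b]$ has $|\var(C)\setminus\dom\rho|>u$}
    \STATE mark $C$ and query all variables in $\var(C)\setminus\dom\rho$ \label{line:query}
  \ENDWHILE
  \STATE choose $i$ such that $t_i$ is exposed and $t_{i-1}$ is not \label{line:choose}
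  \IF{$i<r$}
    \STATE commit to a minimal extension of $\rho$ in $\F$ that witnesses that $t_i$ is exposed \label{line:commit}
  \ENDIF
  \STATE $[a,b]\leftarrow[t_{i-1},t_i]$
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
We assume $(3h+2)u\le m$ and derive a contradiction.

First we check that the moves are legal. Every marked clause has more than $u$ variables that occur in no previously marked clause. The marked clauses survive, and they come from the pools of nodes on one root-to-leaf path. By Claim~\ref{clm:restriction}, they involve fewer than $2hu$ variables in total, including a clause that has just been marked. This bounds the number of queries in line~\ref{line:query}.

When line~\ref{line:commit} is reached, every surviving clause of $\M_{t_i}$ has at most $u$ variables outside $\dom\rho$. As $\F$ is closed under subassignments, a minimal witness adds at most $u$ variables. This line is executed at most $h$ times. Hence $|\rho|<3hu\le m-2u$ throughout, and (S2) and (S3) apply.

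Next, the following invariant holds at the two ends of the current interval.
\begin{enumerate}[(1)]
\item $\rho$ falsifies $C|_\pi$ for some surviving $C\in\M_b$.
\item The time $a$ is not exposed.
\item Every surviving $C\in\M_a$ has $|\var(C)\setminus\dom\rho|\le u$.
\end{enumerate}
It holds initially, because $\M_0$ is empty and the last configuration contains the empty clause. Moves preserve all three statements. By (1) and (2), $t_r$ is exposed and $t_0$ is not, so line~\ref{line:choose} finds an index $i$. For the new interval, (1) is inherited if $i=r$ and is ensured by line~\ref{line:commit} otherwise. Statement (2) holds by the choice of $i$. Statement (3) is inherited if $i=1$ and is ensured by the inner loop otherwise.

At the end $b=a+1$. Let $C$ be the clause in (1). It is not in $\M_a$, by (2). It is not an axiom, because $\rho$ falsifies no axiom of $\Psi$. So $C$ is implied by at most two clauses of $\M_a$. Query the unassigned variables of those among them that survive. By (3) this takes at most $2u$ queries, which are legal. Now $\rho$ falsifies $C|_\pi$ and assigns all variables of the restricted premises, so it falsifies one of them. Thus $a$ is exposed, contradicting (2).

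Therefore $(3h+2)u>m$, that is, $h-1>(m-5u)/(3u)$. It follows that
\[
T\ge r^{h-1}\ge2^{(h-1)u/10}\ge2^{(m-5u)/30}.\qedhere
\]
\end{proof}

\subsection{Warm-up: a tight tradeoff for Tseitin formulas}
Here the adversary hides all faults in an interval of columns. It halves the interval whenever too many edges in it have been fixed.

\begin{theorem}\label{thm:grid}
Every refutation of $\Ts^\oplus_{w,\ell}$ in space at most $2^{w/20}$ has length at least $2^{w(\log(\ell/w)-12)/120}$.
\end{theorem}
\begin{proof}
Let $u=w/2$, $J=\lfloor\log(\ell/w)\rfloor$ and $m=\lfloor uJ/2\rfloor$. We construct a $(u,m)$-strategy for $\Ts_{w,\ell}$. Since $m-5u\ge u(J-11)/2$, Lemma~\ref{lem:split} then gives the theorem.

For an interval $I$ of columns, let $\Gamma_I$ be the subgrid that they induce. Let $\F_I$ consist of the partial assignments $\sigma$ that have a total extension all of whose faults lie in $\Gamma_I$ and are $(\dom\sigma)$-free in $\Gamma_I$. This family is closed under subassignments, and $\F_{I'}\subseteq\F_I$ for $I'\subseteq I$. No member falsifies an axiom, since the vertex of that axiom would be a fault with all its edges in $\dom\sigma$.

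The strategy consists of the pairs $(\rho,\F_I)$ with $\rho\in\F_I$ and $|\rho|\le m$ such that, for some integer $j\ge0$,
\begin{itemize}
\item $|I|\ge\lfloor\ell/2^j\rfloor$,
\item fewer than $u$ edges of $\dom\rho$ lie in $\Gamma_I$, and
\item at least $ju/2$ edges of $\dom\rho$ lie outside $\Gamma_I$.
\end{itemize}
The last condition implies $j\le J$, so $|I|\ge w$.

For (S1), take all columns and $j=0$. For (S2), the set $\dom\rho\cup\{y\}$ has at most $u<w$ edges in $\Gamma_I$, so it leaves a column of $\Gamma_I$ intact. Take a total assignment witnessing $\rho\in\F_I$. Apply Lemma~\ref{lem:move} with $Q=\dom\rho$ to move its faults to that column. Its restriction to $\dom\rho\cup\{y\}$ is then in $\F_I$.

For (S3), let $g$ be the number of edges of $\dom\sigma$ in $\Gamma_I$. Then $g<2u=w$. If $g<u$, keep $I$ and $j$. Otherwise cut $I$ into two intervals of at least $\lfloor|I|/2\rfloor$ columns each. One of them, $I'$, induces at most $g/2<u$ of these edges. At least $ju/2+g/2\ge(j+1)u/2$ edges of $\dom\sigma$ lie outside $\Gamma_{I'}$. As $|\sigma|\le m$, we get $j+1\le J$ and $|I'|\ge\lfloor\ell/2^{j+1}\rfloor\ge w$. So $\Gamma_{I'}$ has an intact column. Lemma~\ref{lem:move}, applied in $\Gamma_I$ with $Q=\dom\sigma$, moves the faults there. Hence $\sigma\in\F_{I'}$, and $(\sigma,\F_{I'})$ is in the strategy with index $j+1$.
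\end{proof}

\subsection{A tradeoff for an arbitrary base formula}
We now construct a strategy for $F^{[w]}$. The adversary plays the decision-tree game on $F$. It decides the secret of a variable only after $w/2$ related variables of $F^{[w]}$ have been fixed.

For a partial assignment $\beta$ to the variables of $F$, let $d(\beta)$ be the least depth of a decision tree that, starting from $\beta$, always reaches a falsified clause of $F$. Call $\beta$ \emph{good} if $d(\beta)\ge\dep(F)-|\beta|$. The empty assignment is good. For $x\notin\dom\beta$ we have $d(\beta)\le1+\max_bd(\beta\cup\{x=b\})$, so a good assignment has a good extension to any further variable. A good assignment with $|\beta|<\dep(F)$ falsifies no clause of $F$.

For a set $Q$ of variables of $F^{[w]}$ and a variable $x$ of $F$, let $\load_Q(x)$ count the members of $Q$ that are shares of $x$ or edges of a grid $\Gamma_D$ with $x$ occurring in $D$. Each member of $Q$ is counted for at most three variables, so
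\begin{equation}\label{eq:load}
\sum_x\load_Q(x)\le3|Q|.
\end{equation}

A grid $\Gamma_D$ is \emph{closed} under $\beta$ if $\beta$ assigns all variables of $D$, and \emph{open} otherwise. Let $\F_\beta$ consist of the partial assignments $\sigma$ that have a total extension $\alpha$, called a \emph{witness}, such that
\begin{enumerate}[(W1)]
\item the secrets under $\alpha$ agree with $\beta$ on $\dom\beta$;
\item every fault of $\alpha$ is $(\dom\sigma)$-free in its grid;
\item $\alpha$ has no fault in a closed grid.
\end{enumerate}
As before, $\F_\beta$ is closed under subassignments, and by (W2) no member falsifies an axiom. Also $\F_{\beta'}\subseteq\F_\beta$ whenever $\beta'$ extends $\beta$.

\paragraph{Changing a secret}
The assignment to which the adversary commits is chosen by the refutation. The next lemma shows that the adversary nevertheless keeps control of every secret of small load.

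\begin{lemma}\label{lem:secret}
Let $\sigma\in\F_\beta$ and $Q=\dom\sigma$, and let $x\notin\dom\beta$ satisfy $\load_Q(x)<w$. If $\beta'=\beta\cup\{x=b\}$ falsifies no clause of $F$, then $\sigma\in\F_{\beta'}$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a witness for $\sigma\in\F_\beta$. Call an index $i\in[w]$ \emph{blocked} if $x_i\in Q$, or if $x_i$ occurs in the charge of the top vertex of a column that is not intact. An edge lies in at most one column, and a charge involves at most one share of $x$. So every member of $Q$ counted in $\load_Q(x)$ blocks at most one index, and the other members block none. Hence some index $i$ is not blocked.

If the secret of $x$ under $\alpha$ is not $b$, flip $x_i$. The assignment still extends $\sigma$, and now (W1) holds for $\beta'$. The only constraints affected belong to top vertices of intact columns, and these vertices are $Q$-free. They lie in grids of clauses containing $x$, which are open under $\beta$. So (W2) still holds, and so does (W3) for $\beta$.

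Let $\Gamma_D$ be closed under $\beta'$ but open under $\beta$. Then $x$ occurs in $D$, so $Q$ has fewer than $w$ edges in $\Gamma_D$. By Lemma~\ref{lem:move} we can flip edges of $\Gamma_D$ outside $Q$ so that at most one fault remains in $\Gamma_D$. Since $\beta'$ assigns all variables of $D$ and does not falsify it, the secrets satisfy $D$. The number of faults in $\Gamma_D$ is therefore even, and so it is zero. These flips affect no other grid and no secret. Doing this for every such $D$ gives a witness for $\sigma\in\F_{\beta'}$.
\end{proof}

\paragraph{Putting everything together}
\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $u=w/2$ and $m=\lfloor u(\dep(F)-1)/3\rfloor$. Consider the pairs $(\rho,\F_\beta)$ such that $\rho\in\F_\beta$, $|\rho|\le m$, $\beta$ is good, and
\[
\dom\beta=\{x:\load_{\dom\rho}(x)\ge u\}.
\]
We show that they form a $(u,m)$-strategy for $F^{[w]}$.

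(S1) Take $\rho=\beta=\emptyset$. Every vertex is $\emptyset$-free and every grid is open, so any total assignment is a witness.

(S2) Let $Q=\dom\rho$, let $y\notin Q$, and let $\alpha$ be a witness for $\rho$. If $y$ is a share or an edge of a closed grid, then $\alpha$ is also a witness for its own restriction to $Q\cup\{y\}$. Otherwise $y$ is an edge of an open grid $\Gamma_D$. Some variable of $D$ has load less than $u$, so $Q\cup\{y\}$ has at most $u<w$ edges in $\Gamma_D$ and leaves a column intact. Apply Lemma~\ref{lem:move} with the set $Q$ to move the faults of $\Gamma_D$ to this column. The resulting assignment extends $\rho$ and is a witness for its restriction to $Q\cup\{y\}$.

(S3) Let $\sigma\in\F_\beta$ extend $\rho$ with $|\sigma|\le\min\{|\rho|+u,m\}$. Put $Q=\dom\sigma$ and $X=\{x:\load_Q(x)\ge u\}$. Then $X\supseteq\dom\beta$, and by \eqref{eq:load} we have $|X|\le3m/u<\dep(F)$. Every $x\notin\dom\beta$ has $\load_Q(x)\le(u-1)+u<w$. Extend $\beta$ to $X$ one variable at a time, keeping it good. Each of these assignments has fewer than $\dep(F)$ variables, so it falsifies no clause of $F$. By Lemma~\ref{lem:secret}, $\sigma$ remains in the corresponding family at every step. For the final assignment $\beta'$, the pair $(\sigma,\F_{\beta'})$ is in the strategy, and $\F_{\beta'}\subseteq\F_\beta$.

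Finally, $m-5u\ge u(\dep(F)-17)/3$ and $2^{u/10}=2^{w/20}$. The theorem follows from Lemma~\ref{lem:split}.
\end{proof}

\paragraph{Optimality}
Lemma~\ref{lem:space} matches Theorems~\ref{thm:lift} and~\ref{thm:grid} up to the constant in the exponent. In the ranges below, its refutations fit in space $2^{w/20}$; for (a), note that $\dep(F)\le3|F|$.

\begin{corollary}\label{cor:tight}
There is a constant $K$ such that the least length of a refutation in space $2^{w/20}$ is
\begin{enumerate}[(a)]
\item $2^{\Theta(w\dep(F))}$ for $\Phi(F,w)$, whenever $w\ge K\log|F|$ and $\dep(F)\ge\max\{34,\log w\}$;
\item $2^{\Theta(w\log\ell)}$ for $\Ts^\oplus_{w,\ell}$, whenever $w\ge K$ and $w^2\le\ell\le2^w$.
\end{enumerate}
\end{corollary}

\section{Consequences for superlinear space}\label{sec:consequences}
We now choose the base formula and answer the Question. We then return to formulas of small width.

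\paragraph{More preliminaries and notation}
In the black pebble game on a directed acyclic graph, a pebble may be placed on a vertex whose predecessors all carry pebbles, and may be removed at any time. The \emph{price} of a vertex is the least number of pebbles that must be in use at once in order to pebble it. We need the following result.

\begin{lemma}[Paul, Tarjan and Celoni \cite{PTC77}]\label{lem:ptc}
For infinitely many $n$ there is a directed acyclic graph with $n$ vertices and in-degree at most $2$ in which some vertex has price $\Omega(n/\log n)$.
\end{lemma}

For a graph $G$ of in-degree at most $2$ and a vertex $z$, the pebbling formula $\Peb(G,z)$ has one variable for each vertex. For each vertex $v$ it has a clause saying that $v$ is true if all predecessors of $v$ are true; for a source this is a unit clause. It also has the clause $\neg z$. Deriving the variables in topological order gives a refutation of length $O(n)$ and width at most $3$. The next bound is known \cite{BIW04,Urq11}. We include its short proof.

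\begin{lemma}\label{lem:pebdepth}
If $z$ has price $p$, then $\dep(\Peb(G,z))\ge p-1$.
\end{lemma}
\begin{proof}
Let $p(v,R)$ be the price of $v$ when the vertices of $R$ carry permanent pebbles free of charge. Pebbling $v$ first and keeping its pebble shows that
\begin{equation}\label{eq:peb}
p(t,R)\le\max\{p(v,R),\ p(t,R\cup\{v\})+1\}.
\end{equation}
An adversary keeps a set $R$ of true vertices and a set $Z$ of false vertices, initially $\emptyset$ and $\{z\}$. Let $P=\min_{t\in Z}p(t,R)$. When a vertex $v\notin R\cup Z$ is queried, the adversary adds it to $Z$ if $p(v,R)\ge P$, which leaves $P$ unchanged. Otherwise it adds $v$ to $R$, and by \eqref{eq:peb} the value $P$ drops by at most $1$. The clause $\neg z$ is never falsified. Any other falsified clause gives a vertex of $Z$ with all predecessors in $R$, and then $P\le1$. So at least $p-1$ queries are needed.
\end{proof}

\subsection{An exponential tradeoff}
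\begin{theorem}\label{thm:main}
For every constant $c\ge1$ there are $12$-CNF formulas of arbitrarily large size $N$ such that
\begin{enumerate}[(1)]
\item each has a resolution refutation of length $N^{O(c)}$, and
\item every resolution refutation in space at most $N^c$ has length $2^{\Omega(N/\log^4N)}$.
\end{enumerate}
The constant in $O(c)$ is absolute, and the constant in $\Omega(\cdot)$ depends on $c$.
\end{theorem}
\begin{proof}
Let $F=\Peb(G,z)$ for an $n$-vertex graph $G$ and a vertex $z$ from Lemma~\ref{lem:ptc}, with $n$ large. Let $w=2\lceil20c\log n\rceil$ and $N=|\Phi(F,w)|$. Then $n\le N=O(nw^4)$, so $N\le n^2$ and $n=\Omega(N/\log^4N)$.

Lemma~\ref{lem:time} gives a refutation of length $O(n)\cdot2^{O(w)}=N^{O(c)}$. On the other hand, $N^c\le n^{2c}\le2^{w/20}$, and $\dep(F)=\Omega(n/\log n)$ by Lemma~\ref{lem:pebdepth}. By Theorem~\ref{thm:lift}, every refutation in space $N^c$ has length $2^{\Omega(wn/\log n)}=2^{\Omega(n)}$.
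\end{proof}

A formula of size $N$ and constant width has $O(N)$ variables, so it has a refutation of length $2^{O(N)}$ in space $O(N)$ by Lemma~\ref{lem:standard}(a). The exponent in (2) is therefore optimal up to the factor $\log^4N$.

\begin{remark}
Other values of $w$ give tradeoffs for larger space. For every $w$, the formula $\Phi(\Peb(G,z),w)$ has size $O(nw^4)$ and a refutation of length $n\cdot2^{O(w)}$, while space $2^{w/20}$ forces length $2^{\Omega(wn/\log n)}$.
\end{remark}

\subsection{Formulas of small path-width}
Let $N=\Theta(w\ell)$ be the size of $\Ts^\oplus_{w,\ell}$, and let $\ell\ge w^2$ with $w$ sufficiently large. Then $\log(\ell/w)=\Omega(\log N)$. So Theorem~\ref{thm:grid} improves \eqref{eq:old} to
\[
T\ \ge\ \big(2^{w/20}/S\big)^{\Omega(\log N)}
\]
for all $S$; the inequality is trivial when $S>2^{w/20}$.

The incidence graph of this formula has path-width $O(w)$. To see this, go through the vertices in the order used in Lemma~\ref{lem:time}. For each clause of the current vertex, form a bag containing that clause and the copies of all edges that meet the vertex or join an earlier vertex to a later one.

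Hence the factor $\log N$ in the exponent of the polynomial-space algorithm of \cite{CLPT11} cannot be avoided by any algorithm whose runs yield resolution refutations of comparable length and space. Their conjecture that the factor is necessary for \emph{all} algorithms is a separate matter, and we do not resolve it.

\section{Conclusions}\label{sec:conclusion}
A polynomial bound on space, of any fixed degree, can raise the length of resolution refutations from polynomial to almost the worst possible value. For the formulas $\Phi(F,w)$, small-space length is determined by the depth of $F$, while a narrow refutation of $F$ is enough for a short refutation in larger space.

We have not optimized the constant $1/20$. The earlier bound of \cite{BBI16}, though much weaker in length, applies up to a larger power of the optimal space. It would be interesting to know whether space $N^c$ can force exponential length on formulas that have refutations of length $N^{c+\epsilon}$, and whether the exponent in Theorem~\ref{thm:main} can be made linear.

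Our argument uses that a clause with few unassigned variables can be falsified by a small commitment. Polynomials and linear inequalities do not have this property. Extending Theorem~\ref{thm:main} to polynomial calculus or to cutting planes would therefore need a different kind of strategy.

\end{document}
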